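\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\FF{\mathbb{F}}
\newcommand\OO{\mathcal{O}}
\newcommand\DD{\mathcal{D}}
\newcommand\pp{\mathfrak{p}}
\newcommand\PP{\mathfrak{P}}
\newcommand\qq{\mathfrak{q}}
\newcommand\rr{\mathfrak{r}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\cc{\mathfrak{c}}
\newcommand\dd{\mathfrak{d}}
\newcommand\ee{\mathfrak{e}}
\newcommand\fl{\mathfrak{l}}
\newcommand\mm{\mathfrak{m}}
\newcommand\nn{\mathfrak{n}}
\newcommand\Sel{\mathrm{Sel}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Nm{\mathrm{N}}
\newcommand\bM{\mathbf{M}}
\newcommand\bT{\mathbf{T}}
\newcommand\leg[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{On the $2$-Selmer ranks of prime twists of elliptic curves}
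\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every elliptic curve over $\QQ$, the primes $p$ for which the quadratic twist by $p$ has a given $2$-Selmer rank have a natural density. For a curve over any number field whose $2$-division field has Galois group $S_3$, and for every $m\geq 1$, we compute the distribution of $2$-Selmer ranks among the twists with exactly $m$ prime factors, ordered by size. The results are unconditional. They rest on the oscillation of a spin symbol, which we prove by Vinogradov's method.
\end{abstract}

\maketitle

\section{Introduction and motivation}
Let $E:y^2=f(x)$ be an elliptic curve over a number field $F$, where $f$ is a monic cubic with discriminant $\Delta$ and splitting field $K$. For $d\in F^\times/F^{\times2}$, let $E^d$ be the quadratic twist by $d$, and put
$$
s(d):=\dim_{\FF_2}\Sel_2(E^d/F).
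$$
This is an upper bound for the rank of $E^d(F)$. Its statistics have been determined in many families by Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD}, Kane \cite{Kane}, Klagsbrun, Mazur and Rubin \cite{KMR2}, and Smith \cite{Smith}. The limit laws in these papers concern twists whose number of prime factors tends to infinity. We consider the opposite extreme.

\begin{theorem}\label{thmQ}
Let $E$ be an elliptic curve over $\QQ$ and let $s\geq0$. The set of primes $p$ with $s(p)=s$ has a natural density, which is a rational number. The same holds for $s(-p)$.
\end{theorem}

For a generic curve we can give the densities in closed form, over any number field and for any fixed number of prime factors. Fix a finite set $S$ of places of $F$ with the following properties:
\begin{itemize}
\item $S$ contains the archimedean places and the places above $2$;
\item the coefficients of $f$ are $S$-integers and $\Delta$ is an $S$-unit;
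\item in every field between $F$ and $K$, the $S$-integers form a principal ideal domain.
\end{itemize}
Every sufficiently large $S$ will do. Given $c=(c_v)\in\prod_{v\in S}F_v^\times/F_v^{\times2}$, let $\Sel(c)$ be the group of classes in $H^1(F,E[2])$ that are unramified outside $S$ and lie in the Kummer image of $E^{c_v}(F_v)$ for each $v\in S$. Put
$$
r(c):=\dim_{\FF_2}\Sel(c),\qquad \chi(c):=\prod_{v\in S}(\Delta,c_v)_v,
$$
where $(\cdot,\cdot)_v$ is the Hilbert symbol. Let $\mathcal F_m(c,X)$ be the set of $d\in F^\times/F^{\times2}$ that map to $c$ and have odd valuation at exactly $m$ primes outside $S$, the product of whose norms is at most $X$. Set
$$
\rho_m(c,s):=\lim_{X\to\infty}\frac{\#\{d\in\mathcal F_m(c,X):s(d)=s\}}{\#\mathcal F_m(c,X)},
$$
if the limit exists. Finally, let $\bM$ be the Markov matrix of \cite[Definition 2.1]{KMR2}. It is indexed by the non-negative integers, and its non-zero entries are
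$$
\bM(r,r+1)=2^{-r}\quad(r\geq0),\qquad \bM(r,r-1)=1-2^{-r}\quad(r\geq1).
$$

\begin{theorem}\label{thmMain}
Suppose that $\Gal(K/F)\cong S_3$. For all $m\geq1$, all $c$ and all $s\geq0$, the limit $\rho_m(c,s)$ exists and equals the $(r(c),s)$ entry of
$$
\left(\frac{(\bM+1)(\bM+2)}{6}\right)^m+\chi(c)\left(\frac{(\bM-1)(\bM-2)}{6}\right)^m .
$$
\end{theorem}

The matrix $\bM$ fixes the constant vector and halves the vector $(2^s-3)_s$. Since $s(d)$ is bounded for fixed $m$, it follows that the mean of $\#\Sel_2(E^d/F)$ over $\mathcal F_m(c,X)$ tends to
$$
3+\bigl(2^{r(c)}-3\bigr)\,\frac{5^m+\chi(c)}{8^m}.
$$
Here is a concrete case.

\begin{corollary}\label{cor11}
Let $E=X_0(11)$ and $p^*=(-1)^{(p-1)/2}p$. The sets of primes with $s(p^*)=0$, $1$ and $2$ have natural densities $\frac5{12}$, $\frac12$ and $\frac1{12}$, respectively.
\end{corollary}

\subsection{Earlier work on prime twists}
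Mazur and Rubin \cite{MR} compare the Selmer groups of two twists through their local conditions. For many primes this determines the Selmer rank in terms of a Frobenius class; see also \cite{BPT}. The comparison is inconclusive for a prime $\pp\notin S$ that splits completely in $K$ and at which every class in $\Sel(c)$ is locally trivial. We call such a prime \emph{critical} for $c$. Twisting at a critical prime either preserves the Selmer rank or raises it by $2$, and the critical primes have positive density. In Corollary~\ref{cor11} they make up one sixth of all primes.

Klagsbrun, Mazur and Rubin \cite{KMR2} get around this difficulty by allowing auxiliary ramified primes, which lets them average over both ramified quadratic characters of $F_\pp$. They also order their twists by a ``fan structure'' rather than by size. They remark that the effect of a single ramified character is probably not determined by \v{C}ebotarev conditions.

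The closest earlier result is due to Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. They treat certain curves over $\QQ$ for which $K$ is a \emph{cyclic cubic} field, and primes that split in a suitable ray class field of $K$. There the Selmer rank is decided by the spin $\leg{\sigma\pi}{\pi}$ of a prime element $\pi$, and they prove that the spin is equidistributed. For a generic curve over $\QQ$ the field $K$ has degree $6$. In that degree the equidistribution theorems of \cite{FIMR} and of Koymans and Milovic \cite{KM2} assume a conjecture on character sums of length $q^{1/6}$ to the modulus $q$.

\subsection{A few words about the proof}
Proposition~\ref{propGov} shows that, for every curve without an $F$-rational point of order $2$, the outcome at a critical prime is decided by one spin, attached to an automorphism $\sigma$ of order $3$. Theorem~\ref{thmSpin} shows that this spin oscillates, so exactly half of the critical primes raise the rank.

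For Theorem~\ref{thmSpin} we use the sieve of \cite{FIMR}, together with their idea of reading the spin of $x$ as a character to the modulus $\sigma x-x$. This modulus does not change when $x$ is translated by an integer of the fixed field $k$ of $\sigma$. Summing over such translates gives character sums over $k$ whose length is about the cube root of the norm of the modulus, whatever the degree of $K$. These are within reach of Burgess's method \cite{Bu}. Passing to a subfield in a spin problem is an idea of Koymans and Milovic \cite{KM1}.

Section~\ref{secGov} contains the algebra. In Section~\ref{secPrimes} we deduce the results on prime twists from Theorem~\ref{thmSpin}, whose proof occupies Sections~\ref{secDom}--\ref{secBil}. Section~\ref{secCount} passes from one prime to $m$ primes.

\subsection{Limitations}
We do not prove that the Selmer rank is independent of all \v{C}ebotarev conditions, and we say nothing about $4$-Selmer groups. For abelian varieties of higher dimension several spins can occur together, and our treatment of the linear sums does not cover that case.

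\section{Governing symbols}\label{secGov}

\subsection{Preliminaries}\label{prelim}
Let $Z$ be a number field and $\Sigma$ a finite set of places of $Z$ containing those above $2$ and $\infty$. Assume that the ring $R$ of $\Sigma$-integers is a principal ideal domain. We identify the non-zero ideals of $R$ with the ideals of $\OO_Z$ coprime to $\Sigma$, and write $\Nm$ for the absolute norm. Put
$$
A:=\prod_{v\in\Sigma}Z_v^\times/Z_v^{\times2}.
$$
The \emph{class} of $x\in Z^\times$ is its image in the finite group $A$. For $x,y\in R$ with $y\neq0$, we write $\leg xy$ for the Jacobi symbol of $x$ modulo the ideal $yR$. It vanishes unless $x$ and $y$ are coprime in $R$.

\begin{lemma}\label{lemCFT}
The following hold.
\begin{enumerate}
\item For non-zero $x,y\in R$ we have $\leg xy=\leg yx\prod_{v\in\Sigma}(x,y)_v$. In particular, for $u\in R^\times$ the symbol $\leg uy$ depends only on the classes of $u$ and $y$.
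\item The map $R^\times/R^{\times2}\to A$ is injective.
\item Let $Z_\Sigma$ be the largest abelian extension of $Z$ of exponent $2$ unramified outside $\Sigma$. There is an isomorphism $A/R^\times\cong\Gal(Z_\Sigma/Z)$ sending the class of a prime element of $R$ to its Frobenius. Hence, for each $a\in A$, the primes with a generator of class $a$ have density $1/\#(A/R^\times)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Hilbert reciprocity. If a unit $u$ has trivial class, then $Z(\sqrt u)/Z$ is unramified and split at $\Sigma$. It is therefore trivial, because $R$ has trivial class group. This gives (2). For the same reason, $A/R^\times$ is the id\`ele class group modulo squares and local units outside $\Sigma$. So (3) follows from class field theory and the \v{C}ebotarev Density Theorem.
\end{proof}

For a field $Z$ between $F$ and $K$, we take $\Sigma$ to be the set of places above $S$ and write $R_Z$, $A_Z$ and $Z_S$. We put $G=\Gal(K/F)$. Note that $K/F$ is unramified outside $S$.

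The spin attached to an involution is known to be governed by local data; see \cite[\S12]{FIMR} and \cite[\S8.1]{MS}. We need this in the following form.

\begin{lemma}\label{lemInv}
Let $\tau\in G$ have order $2$. Let $\pi$ be a prime element of $R_K$ lying above a prime of $F$ that splits completely. Then $\leg{\tau\pi}{\pi}$ depends only on the class of $\pi$.
\end{lemma}
\begin{proof}
Let $K'$ be the fixed field of $\tau$, and consider the binary quadratic form $z\mapsto\mathrm{Tr}_{K/K'}(\pi z^2)$ over $K'$. At the prime below $\pi$ it is $\langle\pi,\tau\pi\rangle$, whose Hasse invariant is $\leg{\tau\pi}{\pi}$. At every other prime not above $S$ it is unimodular and has Hasse invariant $1$. At the places above $S$ its isometry type depends only on the class of $\pi$. The product of all the Hasse invariants is $1$.
\end{proof}

\subsection{Changing one local condition}\label{secLocal}
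Put $V=E[2]$, and identify it with the $2$-torsion of every twist. We use the following facts from \cite[\S4]{PR} and \cite[\S3 and Lemma 5.2]{KMR1}. Each $H^1(F_v,V)$ carries a quadratic form $q_v$ whose associated bilinear form is the Tate pairing. The Kummer image of every local twist of $E$ is Lagrangian, that is, it equals its orthogonal complement and $q_v$ vanishes on it. Finally, $\sum_vq_v(\xi)=0$ for every $\xi\in H^1(F,V)$.

Let $\pp\notin S$, and let $w=\dim E(F_\pp)[2]$ be its \emph{width}. Then $H^1(F_\pp,V)$ has dimension $2w$. The Kummer image of an unramified twist is the unramified subgroup $U$. The Kummer image of a ramified twist meets $U$ trivially \cite[Lemma 2.11]{MR}.

Now fix $b,c\in A_F$ and $\omega\in\{\pm1\}$. Let $\mathcal P(b)$ be the set of primes $\pp\notin S$ with a generator $\varpi\in R_F$ of class $b$. By Lemma~\ref{lemCFT}, $\varpi$ is unique up to squares, and $\leg\Delta\pp=\chi(b)$. Let $\varpi'\in F_\pp$ be the product of $\varpi$ and a local unit with residue symbol $\omega$. Let $L$ be the Kummer image of $E^{\varpi'}(F_\pp)$. We define $r(c;\pp)$ to be the dimension of the group obtained from $\Sel(c)$ by replacing the condition $U$ at $\pp$ by $L$. In particular,
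\begin{equation}\label{coherent}
r(c;\pp)=s(\varpi)\qquad\text{if }b=c\text{ and }\omega=1.
\end{equation}

\begin{lemma}\label{lemTable}
Let $t$ be the dimension of the image of $\Sel(c)$ in $U$. If $(w,t)\neq(2,0)$, then
$$
r(c;\pp)=r(c)+w-2t.
$$
If $(w,t)=(2,0)$, that is, if $\pp$ is critical, then $r(c;\pp)$ is $r(c)$ or $r(c)+2$.
\end{lemma}
\begin{proof}
Let $\Sel^\pp(c)$ be the group obtained by dropping the condition at $\pp$, and let $W$ be its image in $H^1(F_\pp,V)$. Poitou--Tate duality gives $W=W^\perp$, and the sum formula gives $q_\pp(W)=0$. So $W$ is Lagrangian. We have $t=\dim(W\cap U)$. With $t'=\dim(W\cap L)$,
$$
r(c;\pp)=r(c)-t+t'.
$$
Since $U\cap L=0$, we have $t+t'\leq w$. For any three Lagrangians of dimension $w$, the dimensions of their pairwise intersections add up to $w$ modulo $2$ \cite[Proposition 2.4]{KMR1}. Hence $t+t'\equiv w\bmod2$, and the lemma follows.
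\end{proof}

\subsection{The symbol at a critical prime}
Let $e_1,e_2,e_3$ be the roots of $f$, and put $T_i=(e_i,0)\in V$. If $3\mid\#G$, let $\sigma\in G$ be the element of order $3$ with $\sigma e_1=e_2$, and put
$$
[x]:=\leg{\sigma x}{x}\qquad(0\neq x\in R_K).
$$
If $3\nmid\#G$, put $[x]:=1$.

\begin{prop}\label{propGov}
There is a function $\nu:A_K\to\{\pm1\}$, depending on $b$, $c$ and $\omega$, with the following property. If $\pp\in\mathcal P(b)$ is critical for $c$, and $\pi$ is a prime element of $R_K$ above $\pp$ of class $a$, then
$$
r(c;\pp)=r(c)+2\iff\nu(a)[\pi]=1.
$$
\end{prop}
\begin{proof}
Let $\PP=\pi R_K$, so that $F_\pp=K_\PP$. Given $\xi\in H^1(F,V)$, restriction to $K$ followed by the Weil pairing with $T_i$ gives coordinates $\xi_i\in K^\times/K^{\times2}$ with $\xi_1\xi_2\xi_3=1$. We use the same coordinates on $H^1(F_\pp,V)$. The Tate pairing of local classes $x$ and $y$ is then $(x_1,y_2)_\PP(x_2,y_1)_\PP$. The usual $2$-descent formula for the point $(\varpi'e_1,0)$ on $y^2=\prod_i(x-\varpi'e_i)$ shows that $L$ contains
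$$
\lambda=\bigl((e_1-e_2)(e_1-e_3),\ \varpi'(e_1-e_2),\ \varpi'(e_1-e_3)\bigr).
$$

\emph{Step 1: a local criterion.} Since $\pp$ is critical, $W$ maps isomorphically onto $H^1(F_\pp,V)/U$. So there is some $\xi\in\Sel^\pp(c)$ whose coordinates have valuations $(0,1,1)$ modulo $2$ at $\PP$. Take any such $\xi$, and write its localization as $\lambda+u$ with $u\in U$. The form $q_\pp$ vanishes on $\lambda$, $u$ and $\lambda+u$, so $\lambda$ and $u$ are orthogonal. Their pairing is $\leg{u_1}{\PP}$, and hence $u_1=1$.

By the proof of Lemma~\ref{lemTable}, either $W=L$ and the rank rises by $2$, or $W\cap L=0$ and the rank is unchanged. The first case occurs exactly when $u=0$, that is, when $u_2=1$. Therefore
\begin{equation}\label{crit}
r(c;\pp)=r(c)+2\iff \xi_2\,\varpi'(e_1-e_2)\in K_\PP^{\times2}.
\end{equation}

\emph{Step 2: an explicit choice of $\xi$.} Let $\zeta\in H^1(F,V)$ be the corestriction of $\pi\otimes T_1\in H^1(K,V)$. Its restriction to $K$ is $\sum_{g\in G}g\pi\otimes gT_1$, so
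$$
\zeta_i=\prod_{g:\ gT_1\neq T_i}g\pi .
$$
Thus $\zeta$ is unramified outside $S\cup\{\pp\}$ and has valuations $(0,1,1)$ at $\PP$. The difference $\eta=\xi-\zeta$ is therefore unramified outside $S$, and $\zeta+\eta$ satisfies the local conditions at $S$.

The localizations of $\zeta$ at $S$ depend only on $a$. So one and the same $\eta$ has these two properties for all critical primes and all $\pi$ of class $a$. Fix such an $\eta$ for each class $a$ that occurs, and use $\xi=\zeta+\eta$ in \eqref{crit}. We may take $\eta_2\in R_K^\times$.

\emph{Step 3: evaluation.} Modulo squares, $\zeta_2=\Nm_{K/F}(\pi)\prod_{g:\,gT_1=T_2}g\pi$. So the condition in \eqref{crit} reads
$$
\omega\leg{\eta_2(e_1-e_2)}{\pi}\leg{\Nm_{K/F}(\pi)/\varpi}{\pi}\prod_{g:\ gT_1=T_2}\leg{g\pi}{\pi}=1.
$$
The first two numerators are units of $R_K$ whose classes are determined by $a$, $b$ and $c$. By Lemma~\ref{lemCFT}(1), the same is true of the first two symbols. The set $\{g:gT_1=T_2\}$ consists of at most one transposition, together with $\sigma$ if $3\mid\#G$. Lemma~\ref{lemInv} applies to the transposition, and the remaining factor is $[\pi]$.
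\end{proof}

\section{Sums over primes}\label{secPrimes}

\begin{theorem}\label{thmSpin}
Let $K$ be any number field, of degree $n$, with an automorphism $\sigma$ of order $3$ and fixed field $k$. Let $\Sigma$, $R$ and $A$ be as in Section~\ref{prelim} for the field $K$. Assume that $\Sigma$ is stable under $\sigma$ and contains the primes ramified in $K/k$. Then for every $a\in A$ and $X\geq2$,
$$
\sum_{\pi}\leg{\sigma\pi}{\pi}\ll X^{1-\delta},\qquad \delta=10^{-4}n^{-2},
$$
where $\pi$ runs over the prime elements of $R$ of class $a$ with $\Nm(\pi R)\leq X$, taken modulo $R^{\times2}$. The implied constant depends only on $K$ and $\Sigma$.
\end{theorem}

\subsection{Consequences for prime twists}
We return to the setting of Section~\ref{secLocal}. Put
$$
\bT_{1}:=\tfrac13(\bM^2+2),\qquad \bT_{-1}:=\bM.
$$

\begin{prop}\label{propStep}
For every $E$, $b$, $c$, $\omega$ and $s$, the primes with $r(c;\pp)=s$ have a rational relative density in $\mathcal P(b)$. If $G\cong S_3$, this density is $\bT_{\chi(b)}(r(c),s)$.
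\end{prop}
\begin{proof}
Put $H=\Sel(c)$ and $r=r(c)$. Let $K_H/K$ be the extension cut out by the restrictions of the classes in $H$. The Frobenius class of $\pp$ in $K_HF_S/F$ determines $w$, $t$, and whether $\pp\in\mathcal P(b)$. So Lemma~\ref{lemTable} and the \v{C}ebotarev Density Theorem deal with the primes that are not critical.

We count critical primes by counting the $\#G$ primes of $K$ above each of them. Primes of $K$ of degree greater than one over $F$ are negligible. For a completely split $\pp$, the class $a$ of $\pi$ determines whether $\pp\in\mathcal P(b)$, because $\Nm_{K/F}(\pi)$ generates $\pp$. It also determines $t$, because the coordinates of classes in $H$ are represented by units of $R_K$. Choose one $a$ in each relevant coset of $R_K^\times$, and apply Proposition~\ref{propGov} and Lemma~\ref{lemCFT}(3). If $3\nmid\#G$, the outcome is constant for each $a$. If $3\mid\#G$, Theorem~\ref{thmSpin} shows that for each $a$ the two outcomes occur equally often. This proves the first assertion.

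Now let $G\cong S_3$. Then $H^1(G,V)=0$, since $A_3$ has odd order and fixes no non-zero vector. Evaluation of cocycles embeds $\Gal(K_H/K)$ in $\Hom(H,V)$ as a $G$-submodule. As $V$ is absolutely irreducible, the elements of a proper submodule would all vanish on some non-zero $\xi\in H$. Such a $\xi$ would come from $H^1(G,V)$. Hence $\Gal(K_H/K)=\Hom(H,V)$. This module has no non-zero quotient with trivial action, so $K_H\cap KF_S=K$. Also $K\cap F_S=F(\sqrt\Delta)$.

If $\chi(b)=-1$, every prime in $\mathcal P(b)$ has width $1$. If $\chi(b)=1$, the widths $0$ and $2$ occur with relative densities $\frac23$ and $\frac13$. For a prime with Frobenius $g\in G$ we have $U\cong V/(g-1)V$, and localization is evaluation at Frobenius. By the previous paragraph, the localization map is equidistributed in $\Hom(H,V/(g-1)V)$. So $t$ is distributed as the rank of a uniformly random $w\times r$ matrix over $\FF_2$.

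For $w=0$ the Selmer rank is unchanged. For $w=1$ it rises by $1$ with probability $2^{-r}$ and otherwise falls by $1$, which is the law $\bM$. For $w=2$ it falls by $2$ with probability $(1-2^{-r})(1-2^{1-r})$, rises by $2$ with probability $\frac12\cdot2^{-2r}$, and is otherwise unchanged. This is the law $\bM^2$.
\end{proof}

By \eqref{coherent}, this proves Theorem~\ref{thmMain} for $m=1$. Theorem~\ref{thmQ} follows on sorting the numbers $p$, or $-p$, by their classes in $A_\QQ$.

\begin{proof}[Proof of Corollary~\ref{cor11}]
The curve $X_0(11)$ has minimal discriminant $-11^5$, no rational point of order $2$, and trivial $2$-Selmer group. In particular $G\cong S_3$. By \cite[Lemma 2.10]{MR}, an unramified twist does not change the Kummer image at a prime of good reduction, or at a prime of multiplicative reduction where the discriminant has odd valuation. No twist changes it at a real place where the discriminant is negative. So $r(c)=0$ whenever $c$ is the class of some $p^*$ with $p\notin S$. The sign $\chi(c)=\leg{-11}{p}$ takes each value half of the time. Finally, $\bT_{-1}(0,1)=1$, $\bT_1(0,0)=\frac56$ and $\bT_1(0,2)=\frac16$.
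\end{proof}

\subsection{Extending the symbol to ideals}
From here to the end of Section~\ref{secBil} we use the notation of Theorem~\ref{thmSpin}. We write $[x]=\leg{\sigma x}{x}$ and $n_0=[k:\QQ]=n/3$. For an ideal $\nn$ of $\OO_K$ coprime to $\Sigma$, let
$$
a_\nn:=\sum_x[x],
$$
where $x$ runs modulo $R^{\times2}$ over the generators of $\nn R$ of class $a$. For all other $\nn$, put $a_\nn=0$. Summing over generators to obtain a function of ideals follows Milovic \cite{Mi} and \cite{KM2}. By Lemma~\ref{lemCFT}(2) the sum has at most one term. For a unit $u$ we have $[ux]=\leg{\sigma u}{x}[x]$. Hence there is a function $\phi:A\to\{0,\pm1\}$ such that, for $\nn$ coprime to $\Sigma$,
\begin{equation}\label{anygen}
a_\nn=\phi(x)[x]\qquad\text{for every generator $x$ of $\nn R$.}
\end{equation}

We use the following form of Vinogradov's method \cite[Proposition 5.2]{FIMR}. Here $\Lambda$ and $\tau$ are the von Mangoldt and divisor functions on ideals.

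\begin{prop}\label{propSieve}
Let $|a_\nn|\leq1$ and $0<\theta_1,\theta_2<1$. Suppose that for every $\epsilon>0$,
\begin{equation}\tag{A}
\sum_{\Nm\nn\leq X,\ \dd\mid\nn}a_\nn\ll_\epsilon X^{1-\theta_1+\epsilon}
\end{equation}
uniformly in $\dd$, and
\begin{equation}\tag{B}
\sum_{\Nm\mm\leq M}\sum_{\Nm\nn\leq N}\alpha_\mm\beta_\nn a_{\mm\nn}\ll_\epsilon(M+N)^{\theta_2}(MN)^{1-\theta_2+\epsilon}
\end{equation}
uniformly for $|\alpha_\mm|\leq\Lambda(\mm)$ and $|\beta_\nn|\leq\tau(\nn)$. Then
$$
\sum_{\Nm\nn\leq X}a_\nn\Lambda(\nn)\ll_\epsilon X^{1-\frac{\theta_1\theta_2}{2+\theta_2}+\epsilon}.
$$
\end{prop}

We prove (A) with $\theta_1=1/(2000n_0)$ and (B) with $\theta_2=1/(6n)$. Since $\theta_1\theta_2/(2+\theta_2)>10^{-4}n^{-2}$, Theorem~\ref{thmSpin} then follows by discarding higher prime powers and summing by parts.

\section{Fundamental domains}\label{secDom}
We record some standard facts about a fixed number field $Z$ of degree $e$; for the geometry of numbers involved, see \cite[Chapter 6]{Marcus}. Let $\|z\|$ be the largest absolute value of a conjugate of $z$, and for $Y\geq1$ put
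$$
B_Z(Y):=\{z\in\OO_Z:\|z\|\leq Y^{1/e}\}.
$$

\begin{enumerate}
\item[(F1)] There is a cone $\DD\subset Z\otimes\RR$ in which every non-zero principal ideal has the same finite, positive number of generators. The part of $\DD$ of norm at most $1$ is bounded and has Lipschitz parametrizable boundary. This remains true if signs are prescribed at the real places.
\item[(F2)] Let $\Omega$ be a fixed bounded set with Lipschitz parametrizable boundary. Translating $Y^{1/e}\Omega$ by $z\in\OO_Z$ changes its set of lattice points by $O(\|z\|Y^{1-1/e})$ elements.
\item[(F3)] A non-zero ideal $\ee$ has $C_ZY/\Nm\ee+O((Y/\Nm\ee)^{1-1/e})$ non-zero elements in $B_Z(Y)$, and none if $Y<\Nm\ee$. In particular it has $O(Y/\Nm\ee)$ of them.
\item[(F4)] A non-zero ideal has $O_\epsilon(Y^\epsilon)$ generators in $B_Z(Y)$. Hence $B_Z(Y)$ contains $O_\epsilon(Y^\epsilon)$ elements of any given norm, and $O_\epsilon(Y^\epsilon)$ divisors of any of its non-zero elements.
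\item[(F5)] Let $\aaa$ be an odd ideal that is not a square, and let $q$ be a positive integer divisible by all the primes dividing $\aaa$. Then
$$
\sum_{z\in B_Z(Y)}\leg z\aaa\ll qY^{1-1/e}.
$$
Indeed, the sum over each full period cell modulo $q$ vanishes.
\end{enumerate}

In the setting of Section~\ref{prelim}, every ideal class contains an integral ideal $\cc$ supported on $\Sigma$. Fix one in each class. For $\nn$ coprime to $\Sigma$, one of the products $\nn\cc$ is principal. By (F1), $\nn R$ therefore has a generator in $B_Z(C\,\Nm\nn)$ for a constant $C$. After increasing $C$, every generator of $\nn R$ has a representative modulo $R^{\times2}$ in this box.

\section{Linear sums}\label{secLin}

\subsection{A Burgess estimate over $k$}
The next lemma adapts the argument of Burgess \cite{Bu}; compare \cite{HB2} for a two-dimensional version with composite moduli. The character need not be primitive.

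\begin{lemma}\label{lemBurgess}
Let $\qq$ be an odd ideal of $\OO_k$ with radical $\rr$. Suppose that $\Nm\qq\ll X$ and $\Nm\rr\geq X^{3/5}$, and put $Y=X^{29/100}$. Then, uniformly in $h\in\OO_k$,
$$
\sum_{t\in B_k(Y)}\leg{h+t}{\qq}\ll YX^{-1/(2000n_0)}.
$$
\end{lemma}
\begin{proof}
We may assume that $X$ is large. Put $Y_1=X^{27/100}$, $Y_2=X^{1/100}$ and $l=50$. Let $\mathcal U$ be the set of $u\in B_k(Y_1)$ coprime to $\rr$. By (F3) and inclusion--exclusion, $\#\mathcal U\gg Y_1X^{-\epsilon}$.

Replace $t$ by $t+uv$, and average over $u\in\mathcal U$ and $v\in B_k(Y_2)$. By (F2) this changes the sum by $O(YX^{-1/(100n_0)})$. After taking out the factor $\leg u\qq$, we see that the average is
\begin{equation}\label{burg}
\ll\frac{X^\epsilon}{Y_1Y_2}\sum_{x\bmod\rr}\mu(x)|\Psi(x)|,\qquad \Psi(x):=\sum_{v\in B_k(Y_2)}\leg{x+v}{\qq}.
\end{equation}
Here $\mu(x)$ counts the pairs $(t,u)\in B_k(Y)\times\mathcal U$ with $h+t\equiv ux\bmod\rr$. Clearly $\sum_x\mu(x)\ll YY_1$.

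The sum $\sum_x\mu(x)^2$ counts solutions of $(h+t)u'\equiv(h+t')u\bmod\rr$. For fixed $u$ and $u'$, the difference $(z,z')$ of two solutions satisfies $zu'\equiv z'u\bmod\rr$. The norm of $zu'-z'u$ is $O(YY_1)=O(X^{14/25})$, which is less than $\Nm\rr$. So $zu'=z'u$. This equation has $O(Y_1^2)$ solutions $(u,u',z,z')$ with $z=0$, and by (F4) it has $O(YY_1X^\epsilon)$ others. Hence
\begin{equation}\label{energy}
\sum_x\mu(x)^2\ll YY_1X^\epsilon.
\end{equation}

Next expand $\sum_x\Psi(x)^{2l}$ as a sum over $(v_1,\dots,v_{2l})$. There are $O(Y_2^l)$ tuples in which every value occurs at least twice, and each contributes $O(X)$. In any other tuple we may suppose that $v_1$ differs from all the other entries. The sum over $x$ is a product of local sums over the primes $\fl\mid\rr$. If $\fl^2\nmid\qq$ and $\fl$ divides none of the $v_1-v_j$ with $j\geq2$, then Weil's bound shows that the local sum is at most $2l\,\Nm\fl^{1/2}$ in absolute value. Otherwise we bound it by $\Nm\fl$. So the sum over $x$ is
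$$
\ll X^\epsilon\,\Nm\qq^{1/2}\prod_{j=2}^{2l}\Nm\gcd(\rr,v_1-v_j).
$$
By (F3), the sum of $\Nm\gcd(\rr,v_1-v_j)$ over $v_j\neq v_1$ is $O(Y_2\tau(\rr))$. Since $Y_2^l=X^{1/2}$, we obtain
\begin{equation}\label{moment}
\sum_x\Psi(x)^{2l}\ll Y_2^lX+Y_2^{2l}X^{1/2+\epsilon}\ll Y_2^{2l}X^{1/2+\epsilon}.
\end{equation}

H\"older's inequality bounds the sum in \eqref{burg} by
$$
\Bigl(\sum_x\mu(x)\Bigr)^{1-1/l}\Bigl(\sum_x\mu(x)^2\Bigr)^{1/(2l)}\Bigl(\sum_x\Psi(x)^{2l}\Bigr)^{1/(2l)}.
$$
By \eqref{energy} and \eqref{moment}, the expression \eqref{burg} is therefore
$$
\ll YX^\epsilon\left(\frac{X^{1/2}}{YY_1}\right)^{1/100}=YX^{-3/5000+\epsilon},
$$
which suffices.
\end{proof}

\subsection{Descent to the fixed field}

\begin{lemma}\label{lemDescent}
Let $x\in\OO_K$, and let $\aaa$ be an ideal coprime to $\Sigma$ that divides $\sigma x-x$. There is $x_0\in\OO_k$ such that for all $t\in\OO_k$,
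$$
\leg{x+t}{\aaa}=\leg{x_0+t}{\Nm_{K/k}\aaa},
$$
where the symbol on the right is taken in $k$.
\end{lemma}
\begin{proof}
For $z\in\OO_k$ we have $\leg z\aaa=\leg{z}{\Nm_{K/k}\aaa}$. So it suffices to find $x_0$ congruent to $x$ modulo every prime dividing $\aaa$. By the Chinese Remainder Theorem we can work above one prime $\fl$ of $k$ at a time, and $\fl$ is unramified in $K$.

If $\fl$ is inert, the residue of $x$ is fixed by $\sigma$ and so lies in $\OO_k/\fl$. If $\fl$ splits, then $x$ has three residues in $\OO_k/\fl$, which $\sigma$ permutes cyclically. If only one prime above $\fl$ divides $\aaa$, take the residue at that prime. If at least two do, then the three residues are equal.
\end{proof}

\subsection{Proof of (A)}
The sum in (A) is trivially $O(X/\Nm\dd)$, so we may assume that $\Nm\dd\leq X^{1/(100n_0)}$. Write $\nn\cc=(x)$ with $x\in\DD$, as in Section~\ref{secDom}. Apply \eqref{anygen}, and split the sum according to $\cc$ and to the class $a'$ of $x$. We are left with $O(1)$ sums of the shape
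\begin{equation}\label{linsum}
\sum_{x\in X^{1/n}\Omega}\mathbf 1_{\mathcal C}(x)[x].
\end{equation}
Here $\Omega$ is a fixed region as in (F2), which includes the sign conditions. The set $\mathcal C\subset\OO_K$ expresses divisibility by $\dd$, together with the valuations and square classes at the finite places of $\Sigma$. It is periodic modulo $q=q_0\Nm\dd$, where $q_0$ is a fixed positive integer divisible by all finite primes of $\Sigma$.

Put $y=\sigma x-x$. Call $x$ \emph{exceptional} if $y=0$, or if the radical of the integer $|\Nm_{K/\QQ}y|$ is less than $qX^{3/5}$. There are $O(X^\epsilon)$ integers of size $O(X)$ with a given radical. So by (F4) the exceptional $x\in X^{1/n}\Omega$ give $O(qX^{3/5+\epsilon})$ values of $y$. Each $y$ determines $x$ modulo $\OO_k$, and hence arises from $O(X^{1/3})$ points of the region. The exceptional points thus contribute $O(qX^{14/15+\epsilon})$, which is acceptable.

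For the remaining terms of \eqref{linsum}, Lemma~\ref{lemCFT}(1) gives
$$
[x]=\leg yx=\leg xy\prod_{v\in\Sigma}(y,a'_v)_v.
$$
Define $g(x)$ on all of $\OO_K$ to be $\mathbf 1_{\mathcal C}(x)$ times the right-hand side if $x$ is not exceptional, and $0$ otherwise. With $Y=X^{29/100}$, fact (F2) gives
\begin{equation}\label{shift}
\sum_{x\in X^{1/n}\Omega}g(x)=\sum_{x\in X^{1/n}\Omega}\frac1{\#B_k(Y)}\sum_{t\in B_k(Y)}g(x+qt)+O\bigl(qY^{1/n_0}X^{1-1/n}\bigr).
\end{equation}
The error term is $O(X^{1-1/(30n_0)})$.

Fix a non-exceptional $x$ in the region. Translation by $qt$ changes neither $y$ nor membership of $\mathcal C$. It also preserves the residue symbols at the primes dividing $q$. Let $\aaa$ be the part of $y\OO_K$ coprime to $q$, and put $\qq=\Nm_{K/k}\aaa$. By Lemma~\ref{lemDescent},
$$
\Bigl|\sum_{t\in B_k(Y)}g(x+qt)\Bigr|\leq\Bigl|\sum_{t\in B_k(Y)}\leg{x_0+qt}{\qq}\Bigr|=\Bigl|\sum_{t\in B_k(Y)}\leg{h+t}{\qq}\Bigr|,
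$$
where $qh\equiv x_0\bmod\qq$. We have $\Nm\qq\leq|\Nm_{K/\QQ}y|\ll X$. Every rational prime that divides $\Nm_{K/\QQ}y$ but not $q$ lies below a prime dividing $\qq$. As $x$ is not exceptional, the radical of $\qq$ has norm at least $X^{3/5}$. Lemma~\ref{lemBurgess} now shows that \eqref{shift} is $O(X^{1-1/(2000n_0)})$. This proves (A).

\section{Bilinear sums}\label{secBil}
The argument in this section goes back to Friedlander and Iwaniec \cite{FI}; see also \cite{FIMR,KM2}.

\subsection{Twisted multiplicativity}
For non-zero $w,z\in R$ we have
$$
[wz]=[w][z]\leg{\sigma w}{z}\leg{\sigma z}{w}.
$$
Apply reciprocity to the first symbol and $\sigma^{-1}$ to both entries of the second. This gives
\begin{equation}\label{twisted}
[wz]=\pm[w][z]\gamma(w,z),\qquad\gamma(w,z):=\leg{z}{\sigma w\cdot\sigma^2w},
\end{equation}
where the sign depends only on the classes of $w$ and $z$. The symbol $\gamma$ is completely multiplicative in each variable.

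\subsection{Proof of (B)}
Both coefficient sequences are $O((MN)^\epsilon)$. So we may assume that they are bounded by $1$, and then by symmetry that $M\leq N$. For $\mm$ and $\nn$ coprime to $\Sigma$, choose one generator $w\in B_K(CM)$ of $\mm R$ and one generator $z\in B_K(CN)$ of $\nn R$. Split the sum according to the classes of $w$ and $z$. By \eqref{anygen} and \eqref{twisted}, it suffices to bound
$$
Q=\sum_w\sum_z\alpha_w\beta_z\gamma(w,z),\qquad|\alpha_w|,|\beta_z|\leq1.
$$
Let $l=3n$ and $B=B_K(C^lN^l)$. By H\"older's inequality and multiplicativity,
$$
|Q|^l\ll M^{l-1}\sum_w\Bigl|\sum_z\beta_z\gamma(w,z)\Bigr|^l=M^{l-1}\sum_w\sum_{z\in B}\alpha'_w\beta'_z\gamma(w,z),
$$
where $|\alpha'_w|=1$ and, by (F4), $\beta'_z\ll N^\epsilon$. The Cauchy--Schwarz inequality in $z$ gives
\begin{equation}\label{CS}
|Q|^{2l}\ll M^{2l-2}N^{l+\epsilon}\sum_{w_1,w_2}\Bigl|\sum_{z\in B}\gamma(w_1w_2,z)\Bigr|.
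\end{equation}

Let $\aaa=w_1w_2R$, so that $\Nm\aaa\leq M^2$. If $\sigma\aaa\cdot\sigma^2\aaa$ is not a square, then (F5) with $q=\Nm\aaa$ bounds the inner sum by $O(M^2N^{l-3})$.

If it is a square, then the squarefree part of $\aaa$ is fixed by $\sigma$. Having no ramified factor, this part is extended from an ideal $\mathfrak b$ of $k$. The number of such $\aaa$ is $\ll\sum_{\mathfrak b}(M^2/\Nm\mathfrak b^3)^{1/2}\ll M$. They account for $O(M^{1+\epsilon})$ pairs $(w_1,w_2)$, for which we use the trivial bound $O(N^l)$.

The double sum in \eqref{CS} is thus $\ll M^{1+\epsilon}N^l+M^4N^{l-3}\ll MN^{l+\epsilon}$. Hence
$$
Q\ll M^{1-1/(6n)}N^{1+\epsilon}.
$$
This is (B) with $\theta_2=1/(6n)$, and the proof of Theorem~\ref{thmSpin} is complete.

\section{Counting twists with several prime factors}\label{secCount}
We now prove Theorem~\ref{thmMain} for $m\geq2$. Throughout, $G\cong S_3$, and implied constants may depend on $E$, $S$ and $m$.

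\subsection{Adding one prime at a time}
Let $\mathcal T(X)$ be the set of $m$-element sets of primes outside $S$ whose norms have product at most $X$. We list each set as $(\pp_1,\dots,\pp_m)$, in order of increasing norm. By Lemma~\ref{lemCFT}(2), an element $d\in\mathcal F_m(c,X)$ is determined by its tuple in $\mathcal T(X)$.

Let $\mathcal B\subset A_F$ be a set of representatives for $A_F/R_F^\times$. We can write $d=\varpi_1\cdots\varpi_m$, where $\varpi_j\in R_F$ generates $\pp_j$ and has class $b_j$, with
\begin{equation}\label{classes}
b_1,\dots,b_{m-1}\in\mathcal B,\qquad b_1\cdots b_m=c.
\end{equation}
The $\varpi_j$ are unique up to squares.

Fix classes $b_j$ satisfying \eqref{classes}, and prescribe the signs $\leg{\varpi_j}{\pp_i}$ for $i<j$. By reciprocity these data also fix the signs for $i>j$. Hence they fix
$$
\omega_j:=\prod_{i\neq j}\leg{\varpi_i}{\pp_j}.
$$
Put $S_j=S\cup\{\pp_1,\dots,\pp_j\}$. This set has the three properties required of $S$. Extend $c$ to a class $c^{(j)}$ at $S_j$, whose component at $\pp_i$ is $\varpi_i$ times a unit with residue symbol $\omega_i$. With our data fixed, $r(c^{(j)})$ depends only on $\pp_1,\dots,\pp_j$, and $r(c^{(m)})=s(d)$.

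Put $s_0=r(c)$ and fix $s_1,\dots,s_m\geq0$. Let $I_j(\pp_1,\dots,\pp_j)$ be the indicator of the following conditions:
\begin{itemize}
\item $\pp_j$ has a generator $\varpi_j$ of class $b_j$;
\item the signs $\leg{\varpi_j}{\pp_i}$ for $i<j$ are as prescribed;
\item $r(c^{(j)})=s_j$.
\end{itemize}
We use $I_j$ only when $I_1\cdots I_{j-1}=1$. The first two conditions say that $\pp_j$ has a generator in a given class relative to $S_{j-1}$. Adding a prime to $S$ doubles $\#(A_F/R_F^\times)$. So Lemma~\ref{lemCFT}(3) and Proposition~\ref{propStep}, applied to $S_{j-1}$, show that the primes $\pp_j$ with $I_j=1$ have density
$$
\mu_j:=\frac{\bT_{\chi(b_j)}(s_{j-1},s_j)}{2^{j-1}\,\#\mathcal B}.
$$
This does not depend on $\pp_1,\dots,\pp_{j-1}$. It remains to let all the primes grow together.

\begin{lemma}\label{lemJoint}
The mean of $I_1\cdots I_m$ over $\mathcal T(X)$ tends to $\mu_1\cdots\mu_m$.
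\end{lemma}
\begin{proof}
\emph{Step 1: reduction to boxes.} Landau's argument, applied to the Prime Ideal Theorem, gives
\begin{equation}\label{landau}
\#\mathcal T(X)\sim\frac{X(\log\log X)^{m-1}}{(m-1)!\,\log X}.
\end{equation}
Put $D=13[K:\QQ]$. We claim that all but $o(\#\mathcal T(X))$ tuples satisfy
\begin{equation}\label{spread}
\Nm\pp_1\geq(\log X)^{10},\qquad\Nm\pp_j\geq\Nm\pp_{j-1}^{\,D}\quad(2\leq j\leq m).
\end{equation}
Indeed, $\Nm(\pp_1\cdots\pp_{m-1})\leq X^{1-1/m}$, so for given $\pp_1,\dots,\pp_{m-1}$ there are
$$
\ll\frac{X}{\Nm(\pp_1\cdots\pp_{m-1})\log X}
$$
choices of $\pp_m$. Sum this by Mertens' theorem. A failure of the first inequality in \eqref{spread} replaces one factor $\log\log X$ by $O(\log\log\log X)$. A failure of the second with $j<m$ replaces one factor by $O(1)$. So does a failure with $j=m$, since apart from $O(\sqrt X)$ tuples it forces $\Nm\pp_{m-1}\geq X^{1/(2mD)}$. This proves the claim.

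Fix a small $\kappa>0$, and divide the range of each norm into intervals $[P,(1+\kappa)P)$. Consider the resulting boxes $J_1\times\dots\times J_m$ of primes that contain a tuple of $\mathcal T(X)$ satisfying \eqref{spread}. Their union lies in $\mathcal T((1+\kappa)^mX)$. By \eqref{landau}, it differs from $\mathcal T(X)$ in a proportion $O(\kappa)+o(1)$ of the tuples. It therefore suffices to prove the lemma uniformly in these boxes, for fixed $\kappa$.

Let $P_j$ be the lower endpoint for $J_j$. Then $P_1\gg(\log X)^{10}$, $P_j\gg P_{j-1}^D$, and $\#J_j\asymp_\kappa P_j/\log P_j$. We will show that, for each $j$,
\begin{equation}\label{peel}
\underset{\pp_1,\dots,\pp_{j-1}}{\mathrm{mean}}\ I_1\cdots I_{j-1}\Bigl|\underset{\pp_j\in J_j}{\mathrm{mean}}\,I_j-\mu_j\Bigr|=o(1).
\end{equation}
Applying this for $j=m,m-1,\dots,1$ proves the lemma.

\emph{Step 2: expansion of $I_j$.} For a prime $\pp$ of width $0$, $1$ or $2$, let $Z$ be $F$, $F(e_1)$ or $K$, respectively. Let $\pi$ run modulo $R_Z^{\times2}$ over the prime elements of $R_Z$ of degree one above $\pp$. The number of these depends only on the width.

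For fixed $\pp_1,\dots,\pp_{j-1}$ and fixed width, the value of $I_j$ at $\pp$ is determined by the class of $\pi$ relative to $S_{j-1}$, together with $[\pi]$ if the width is $2$. For the conditions on $\varpi_j$, this holds because $\Nm_{Z/F}(\pi)$ generates $\pp$. The number $t$ in Lemma~\ref{lemTable} is read off from the symbols $\leg{\xi_i}{\pi}$ with $T_i\in E(Z)$, where the $\xi_i$ are $S_{j-1}$-units of $Z$. The critical case is covered by Proposition~\ref{propGov}.

The class of $\pi$ relative to $S_{j-1}$ consists of its class in $A_Z$ and its residue symbols at the primes of $Z$ above $\pp_1,\dots,\pp_{j-1}$. Hence $I_j$ is a linear combination, with $O(1)$ terms and bounded coefficients, of the functions
\begin{equation}\label{terms}
\pp\longmapsto\sum_{\pi}\beta(\pi)\leg\pi\aaa.
\end{equation}
Here $\aaa$ is a squarefree product of primes of $Z$ above $\pp_1,\dots,\pp_{j-1}$. The function $\beta$ is the indicator of a width and of a class in $A_Z$, possibly multiplied by $[\pi]$ if the width is $2$. There are finitely many possible $\beta$, and they do not depend on the earlier primes.

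Each function \eqref{terms} has a limiting mean over the primes. If it contains the factor $[\pi]$, this mean is $0$ by Theorem~\ref{thmSpin} for $S_{j-1}$. If it does not, the mean exists by the \v{C}ebotarev Density Theorem, and it is again $0$ when $\aaa\neq(1)$. To see this, note that by Lemma~\ref{lemCFT}(3) for $S_{j-1}$, all patterns of residue symbols are equally likely among prime elements of a given class in $A_Z$. The width condition does not disturb this. For width $2$ it removes a negligible set. For width $1$ it is, up to a negligible set, the class condition $\leg\Delta\pi=-1$. For width $0$ it selects two thirds of each pattern when $\leg\Delta\pi=1$, as in Proposition~\ref{propStep}, and nothing otherwise.

It follows that the limiting means of the terms with $\aaa=(1)$ combine to give $\mu_j$. These terms come from a fixed finite list, and $P_j\to\infty$. So their means over $J_j$ combine to give $\mu_j+o(1)$, uniformly.

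\emph{Step 3: the terms with $\aaa\neq(1)$.} Such an $\aaa$ has a non-trivial part above $\pp_i$ for some $i<j$. Fix the other earlier primes and the part of $\aaa$ above them, and absorb that part into $\beta$. Let $\mathcal A$ be the set of non-trivial squarefree ideals of $Z$ supported above a single prime of $J_i$. It has $O(\#J_i)$ elements, each of norm $O(P_i^6)$. We must bound
$$
\mathcal E:=\sum_{\aaa\in\mathcal A}\Bigl|\sum_{\pp\in J_j}\sum_\pi\beta(\pi)\leg\pi\aaa\Bigr|.
$$
By Section~\ref{secDom}, we may take each $\pi$ in $B_Z(CP_j)$. Replace the absolute values by signs, apply the Cauchy--Schwarz inequality in $\pi$, and extend the sum over $\pi$ to the whole box. For $\aaa\neq\aaa'$ the product $\aaa\aaa'$ is not a square, so (F5) gives
\begin{align*}
\mathcal E^2&\ll\#J_j\sum_{\aaa,\aaa'\in\mathcal A}\Bigl|\sum_{z\in B_Z(CP_j)}\leg{z}{\aaa\aaa'}\Bigr|\\
&\ll\#J_j\Bigl(\#J_i\,P_j+(\#J_i)^2P_i^{12}P_j^{1-1/[K:\QQ]}\Bigr)\ll\#J_i\,\#J_j\,P_j.
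\end{align*}
The last step uses $P_j\gg P_i^D$. Hence
$$
\frac{\mathcal E}{\#J_i\,\#J_j}\ll_\kappa\left(\frac{\log X}{\#J_i}\right)^{1/2}=o(1),
$$
because $P_i\gg(\log X)^{10}$. This proves \eqref{peel}.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thmMain}}
Sum the result of Lemma~\ref{lemJoint} over $s_1,\dots,s_{m-1}$, over the $2^{m(m-1)/2}$ choices of signs, and over the classes \eqref{classes}. We obtain
$$
\lim_{X\to\infty}\frac{\#\{d\in\mathcal F_m(c,X):s(d)=s\}}{\#\mathcal T(X)}=\frac1{(\#\mathcal B)^m}\sum_{b_1,\dots,b_{m-1}\in\mathcal B}\bigl(\bT_{\chi(b_1)}\cdots\bT_{\chi(b_m)}\bigr)(r(c),s).
$$
Summing over $s$ shows that $\#\mathcal F_m(c,X)\sim\#\mathcal T(X)/\#\mathcal B$. Since $\Delta$ is not a square, $\chi$ is a non-trivial character of $A_F/R_F^\times$. So the vector $(\chi(b_1),\dots,\chi(b_m))$ is equidistributed among the sign vectors with product $\chi(c)$. Hence $\rho_m(c,s)$ is the $(r(c),s)$ entry of
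$$
\frac1{2^{m-1}}\sum_{\varepsilon_1\cdots\varepsilon_m=\chi(c)}\bT_{\varepsilon_1}\cdots\bT_{\varepsilon_m}=\left(\frac{\bT_1+\bT_{-1}}2\right)^m+\chi(c)\left(\frac{\bT_1-\bT_{-1}}2\right)^m.
$$
As $(\bT_1\pm\bT_{-1})/2=(\bM\pm1)(\bM\pm2)/6$, the theorem follows. \qed

\end{document}
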